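\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\f}{\underline{\mathbf{f}}}
\newcommand{\g}{\underline{\mathbf{g}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
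\newcommand{\KK}{\mathbb{K}}
\newcommand{\Lt}{\otimes^{\mathbf{L}}}

\title[Closed support over complete intersections]{Frobenius systems and closed support for the local cohomology of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 13D45; Secondary: 13A35, 13D05, 14B15}

\begin{document}

\begin{abstract}
Let $S$ be a Noetherian ring of prime characteristic $p>0$ whose local rings are complete intersections. We show that $H^i_I(S)$ has Zariski closed support for every ideal $I$ and every $i$, with no restriction on the codimension. The proof shows that the vanishing of $H^i_I(S)$ at a prime is accounted for by a single map of Koszul complexes, in a way that survives base change along the Frobenius homomorphism. The same method shows that the Koszul cohomology of an $F$-finite $F$-module has closed support, and that cohomological dimension is upper semicontinuous over every Noetherian ring of prime characteristic. We also construct, over any field, a normal Gorenstein domain with a local cohomology module whose support is not closed.
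\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a Noetherian ring of prime characteristic $p>0$, and let $I$ be an ideal with generators $g_1,\ldots,g_r$. The module $H^i_I(S)$ is the direct limit of the Koszul cohomology modules on the sequences $g_1^{p^e},\ldots,g_r^{p^e}$, and each of these Koszul complexes is the base change of the preceding one along the Frobenius homomorphism. The support of $H^i_I(S)$ is thus a countable union of closed sets. It is itself closed exactly when $H^i_I(S)$ has finitely many minimal primes.

When $S$ is regular, the Frobenius homomorphism is flat, so the entire system of Koszul cohomology modules is determined by its first map. In that case $H^i_I(S)$ has only finitely many associated primes, by work of Huneke and Sharp \cite{HS} and Lyubeznik \cite{Lyu}. This finiteness is lost over hypersurfaces, as examples of Katzman \cite{Kat02} and of Singh and Swanson \cite{SS} show. Whether the support must nevertheless be closed was studied by Huneke, Katz, and Marley \cite{HKM}. Bhatt and Ma recently showed that it need not be: over every field, there is a normal domain of dimension five for which some $H^2_I(S)$ has infinitely many minimal primes \cite{BM}.

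Hochster has asked whether the support is closed when the ring is a complete intersection \cite[Question 2]{Hoc}. Suppose that $S=R/\f$, where $R$ is a regular ring of characteristic $p$ and $\f=f_1,\ldots,f_c$ is a regular sequence. For $c=1$, the answer is affirmative by theorems of Hochster and N\'u\~nez-Betancourt \cite{HNB} and of Katzman and Zhang \cite{KZ}, which control the kernel and cokernel of $f_1$ on $H^j_I(R)$. For arbitrary $c$, Canton and Lewis \cite{CL} resolve $R/\f$ by local cohomology modules with compatible Frobenius actions. They deduce that $H^{\hgt(I/\f)+c}_{I/\f}(R/\f)$ has closed support, provided that $\f$ is permutable and that the ideal $I\supseteq\f$ satisfies $H^j_I(R)=0$ for $\hgt(I)<j<\hgt(I)+c$. Gintz and Zhang \cite{GZ} settle the case $c=2$ for all ideals and all degrees, by analyzing the spectral sequence formed by the Koszul cohomology of the modules $H^j_I(R)$. To our knowledge, the question has remained open for every $c\geq 3$.

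The purpose of this paper is to answer it completely in prime characteristic.

\begin{theorem*}
Let $S$ be a Noetherian ring of prime characteristic $p>0$ such that $S_P$ is a complete intersection for every nonmaximal prime $P$. Then $H^i_I(S)$ has Zariski closed support for every ideal $I$ and every $i\geq 0$.
\end{theorem*}

In particular, the theorem applies to $R/\f$ for every $c$. It does not require $S$ to be $F$-finite, excellent, or a homomorphic image of a regular ring.

Rather than compare $S$ with a regular ring, we measure directly the failure of Frobenius base change to commute with cohomology. If $K$ is a complex of free modules and $W$ is the cokernel of $K^i\to K^{i+1}$, there is an exact sequence
\[
H^i(K)\otimes_S F^e_*S\to H^i(K\otimes_S F^e_*S)\to \Tor_1^S(W,F^e_*S)\to 0.
\]
By a theorem of Peskine and Szpiro \cite{PS}, the last term is zero when $W$ has finite projective dimension. This cannot be expected for an individual Koszul complex over a singular ring. It is enough, however, that the \emph{map} between the cokernels for two Koszul complexes factor through a module of finite projective dimension. Such a factorization involves only finitely generated modules, so if it exists at a prime, then it exists in a neighborhood.

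To find the factorization we pass to the limit. Over a local complete intersection, the vanishing of $H^i_I(S)$ forces the corresponding cokernel in the \v{C}ech complex to have finite flat dimension. In characteristic $p$, this follows from the rigidity theorem of Avramov and Miller \cite{AM}, in the form for arbitrary modules due to Funk and Marley \cite{FM}. The approximation theory of Auslander and Buchweitz \cite{AB} then brings us back to a finite stage. The idea of propagating one vanishing statement by Frobenius goes back to Lyubeznik. It underlies \cite{Lyu}, as well as the argument recorded in \cite{Kat05} that $H^r_I(S)$ has closed support when $I$ has $r$ generators.

Section 2 describes the maps of complexes whose vanishing on cohomology is preserved by Frobenius, and Section 3 shows how to produce them. In Section 4 we prove the theorem above, along with two companion results. The Koszul cohomology of an $F$-finite $F$-module on any sequence has closed support, which answers a question of Gintz and Zhang. Over an arbitrary Noetherian ring of characteristic $p$, the highest nonzero local cohomology module has closed support. In Section 5 we adapt the idea of Bhatt and Ma to show that the theorem fails for a normal Gorenstein domain whose singular locus is a curve.

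We do not settle Hochster's question in characteristic zero or in mixed characteristic. The results of Section 3 on local cohomology hold in every characteristic, but the propagation step is false in characteristic zero (Example \ref{roberts}). What we obtain there is that the vanishing of $H^i_I(S)$ over a complete intersection persists modulo all but finitely many primes (Theorem \ref{modp}).

\section{Frobenius Systems}

All rings are commutative and Noetherian, and complexes are indexed cohomologically. A local ring is a \emph{complete intersection} if its completion is the quotient of a regular local ring by a regular sequence. We say that a complex is \emph{of finite type} if its terms are finitely generated free modules and are zero in all sufficiently large degrees.

If $S$ has prime characteristic $p>0$, then $F^e_*S$ denotes $S$ regarded as an algebra over itself by the $e$th power of the Frobenius homomorphism. We write $\F^e(-)=-\otimes_S F^e_*S$ for the base change functor, with values regarded as modules over $F^e_*S=S$. On a complex of finite type, $\F^e$ raises the entries of each matrix to the $p^e$th power.

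\subsection{Definition and examples}

The following is the analogue for complexes of a generating morphism in the sense of \cite{Lyu}.

\begin{definition}
Let $S$ be a ring of prime characteristic $p>0$. A \emph{Frobenius system} over $S$ is a direct system
\[
K_0\xrightarrow{\beta}K_1\xrightarrow{\F(\beta)}K_2\xrightarrow{\F^2(\beta)}\cdots,
\qquad K_e=\F^e(K_0),
\]
where $K_0$ is a complex of finite type and $\beta:K_0\to\F(K_0)$ is a map of complexes.
\end{definition}

The limit $C=\varinjlim K_e$ is a complex of flat modules, and $\F(C)\cong C$. Applying $\F^n$ to the transition map $K_0\to K_e$ gives the transition map $K_n\to K_{n+e}$. The base change of a Frobenius system along any ring homomorphism is again a Frobenius system.

\begin{example}\label{cech}
Let $\g=g_1,\ldots,g_r$ generate an ideal $I$ in a ring $S$ of any characteristic. Let $K(\g^{[t]})$ be the tensor product of the complexes $S\xrightarrow{g_j^t}S$, each placed in degrees $0$ and $1$. For $s\leq t$ there is a map $K(\g^{[s]})\to K(\g^{[t]})$, given on the $j$th factor by $1$ in degree $0$ and by $g_j^{t-s}$ in degree $1$. The direct limit is the \v{C}ech complex $\check{C}(\g;S)$, whose $i$th cohomology is $H^i_I(S)$. In characteristic $p$, the complexes $K(\g^{[p^e]})$ form a Frobenius system with the same limit.
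\end{example}

\begin{example}\label{fmod}
Let $R$ be a regular ring of characteristic $p$, so that $\F$ is exact \cite{Kunz}. An $F$-finite $F$-module is a module $M=\varinjlim\F^e(L)$, where $L$ is finitely generated and the transition maps are obtained by applying $\F^e$ to a map $L\to\F(L)$. Choose a resolution $K_0$ of $L$ by finitely generated free modules. Then $\F(K_0)$ resolves $\F(L)$, so the given map lifts to $\beta:K_0\to\F(K_0)$. The limit $C$ of this Frobenius system is a flat resolution of $M$. For any $R$-algebra $S$, the module $\Tor_l^R(M,S)=H^{-l}(C\otimes_RS)$ is therefore a cohomology module of the limit of a Frobenius system over $S$.
\end{example}

\subsection{Negligible maps}

For a complex $K$ with differentials $d^j$, we set
\[
W^i(K):=\Coker\left(d^i:K^i\to K^{i+1}\right).
\]
The functor $W^i$ commutes with base change and with direct limits. The next lemma is standard, and is part of an exact sequence of Auslander. We include the proof because the naturality will be important.

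\begin{lemma}\label{sequence}
Let $K$ be a complex of flat $S$-modules and let $N$ be an $S$-module. There is an exact sequence, natural in $K$,
\[
H^i(K)\otimes_SN\to H^i(K\otimes_SN)\to\Tor_1^S(W^i(K),N)\to 0.
\]
\end{lemma}
\begin{proof}
Let $Z$ and $B$ be the kernel and the image of $d^i$. Since $K^{i+1}$ is flat, $\Tor_1^S(W^i(K),N)$ is naturally the kernel of $B\otimes N\to K^{i+1}\otimes N$. The sequence $Z\otimes N\to K^i\otimes N\to B\otimes N\to 0$ is exact. Hence the kernel of $d^i\otimes N$ maps onto $\Tor_1^S(W^i(K),N)$, and the kernel of this surjection is the image of $Z\otimes N$. That image contains the image of $d^{i-1}\otimes N$, and passing to the quotient gives the sequence.
\end{proof}

\begin{definition}
Let $S$ be a ring of any characteristic. A map $K\to K''$ between complexes of finite type is \emph{$i$-negligible} if it is a composite $K\xrightarrow{\alpha}K'\xrightarrow{\psi}K''$, with $K'$ of finite type, such that
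\begin{enumerate}
\item $W^i(\alpha)$ factors through a finitely generated module of finite projective dimension, and
\item $H^i(\psi)=0$.
\end{enumerate}
\end{definition}

An $i$-negligible map remains $i$-negligible if it is followed by any other map of complexes of finite type.

\begin{proposition}\label{propagate}
Let $S$ be a ring of prime characteristic $p>0$, and let $\varphi$ be an $i$-negligible map. Then $H^i(\F^n(\varphi))=0$ for all $n\geq 0$. Consequently, if $(K_e)$ is a Frobenius system with limit $C$, and if $K_0\to K_e$ is $i$-negligible for some $e$, then $H^i(C)=0$.
\end{proposition}
\begin{proof}
Write $\varphi=\psi\alpha$ as in the definition, and let $Y$ be the module through which $W^i(\alpha)$ factors. Put $N=F^n_*S$. Since $Y$ is finitely generated and has finite projective dimension, $\Tor_1^S(Y,N)=0$ by \cite[Th\'eor\`eme I.1.7]{PS}. Thus $\alpha$ induces the zero map from $\Tor_1^S(W^i(K),N)$ to $\Tor_1^S(W^i(K'),N)$.

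Let $\eta\in H^i(K\otimes N)$. By Lemma \ref{sequence}, the image of $\eta$ in $H^i(K'\otimes N)$ comes from an element of $H^i(K')\otimes N$. That element is killed by $H^i(\psi)\otimes N$, so $\eta$ maps to zero in $H^i(K''\otimes N)$. This proves the first statement. For a Frobenius system, it says that $H^i(K_n)\to H^i(K_{n+e})$ is zero for every $n$, so the direct limit $H^i(C)$ is zero.
\end{proof}

\begin{example}\label{roberts}
There is no analogue of Proposition \ref{propagate} in characteristic zero. Let $k$ be a field, and consider the hypersurface
\[
S=k[x_1,x_2,x_3,y_1,y_2,y_3]/(x_1^2x_2^2x_3^2-y_1x_1^3-y_2x_2^3-y_3x_3^3)
\]
with $\g=x_1,x_2,x_3$. The map $K(\g)\to K(\g^{[3]})$ is $3$-negligible, because $W^3(K(\g))=0$ and the map on $H^3$ is multiplication by $x_1^2x_2^2x_3^2$ into $S/\g^{[3]}$. So $H^3_{\g}(S)=0$ if $k$ has positive characteristic. Roberts showed that $H^3_{\g}(S)\neq 0$ if $k$ has characteristic zero \cite{Rob}.
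\end{example}

\section{The Flat Dimension of the Cokernel}

We now turn to the converse problem of producing a negligible map from the vanishing of $H^i(C)$. The first step is to show that $W^i(C)$, which is usually not finitely generated, has finite flat dimension.

\subsection{Rigidity over a complete intersection}

Funk and Marley prove the following \cite[Theorem 1.1]{FM}, extending a theorem of Avramov and Miller \cite{AM} by way of an argument of Dutta \cite{Dut}. If $S$ is a local complete intersection of prime characteristic, and $W$ is any $S$-module with $\Tor_j^S(W,F^e_*S)=0$ for some $j>0$ and some $e>0$, then $W$ has finite flat dimension.

\begin{proposition}\label{rigidp}
Let $S$ be a local complete intersection of prime characteristic $p>0$, and let $C$ be the limit of a Frobenius system over $S$. If $H^i(C)=0$, then $W^i(C)$ has finite flat dimension.
\end{proposition}
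\begin{proof}
By Lemma \ref{sequence}, $\Tor_1^S(W^i(C),F_*S)$ is a homomorphic image of $H^i(\F(C))\cong H^i(C)=0$. Now apply the theorem of Funk and Marley.
\end{proof}

For the \v{C}ech complex, the same conclusion holds in every characteristic. The proof below is independent of \cite{FM}. It uses the embedding of $R/\f$ into $H^c_{\f}(R)$ that is the starting point of \cite{CL}, and its first step is the argument given there for the nesting of supports.

\begin{theorem}\label{rigid}
Let $S$ be a local complete intersection of any characteristic, let $\g$ generate an ideal $I$, and let $C=\check{C}(\g;S)$. If $H^i_I(S)=0$, then $W^i(C)$ has finite flat dimension.
\end{theorem}
\begin{proof}
Flat dimension is unchanged by faithfully flat base change. We may therefore assume that $S=R/\f$, where $R$ is a regular local ring and $\f=f_1,\ldots,f_c$ is a regular sequence. Let $G$ be the \v{C}ech complex over $R$ on the sequence consisting of $\f$ and lifts of $\g$. Then $G\otimes_RS=C$, and the cohomology of $G$ is $\f$-power torsion.

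The module $H^c_{\f}(R)$ is the increasing union of the modules $R/(f_1^n,\ldots,f_c^n)$, the first of which is $S$. Consider the resulting exact sequence
\begin{equation}\label{embedding}
0\to S\to H^c_{\f}(R)\to Q\to 0.
\end{equation}
The associated graded module of $R/(f_1^n,\ldots,f_c^n)$ for the $\f$-adic filtration is $S[X_1,\ldots,X_c]/(X_1^n,\ldots,X_c^n)$, and its last nonzero piece is the copy of $S$ in \eqref{embedding}. So both $H^c_{\f}(R)$ and $Q$ are increasing unions of modules that have finite filtrations with factors isomorphic to $S$. For any complex $A$ of $R$-modules, it follows that
\begin{equation}\label{devissage}
H^j(A\Lt_RS)=0\quad\Longrightarrow\quad H^j(A\Lt_RH^c_{\f}(R))=H^j(A\Lt_RQ)=0.
\end{equation}
Moreover, $\check{C}(\f;R)$ is quasi-isomorphic to $H^c_{\f}(R)[-c]$. If the cohomology of $A$ is $\f$-power torsion, we thus have
\begin{equation}\label{shift}
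H^j(A\Lt_RH^c_{\f}(R))\cong H^{j+c}(A).
\end{equation}

Taking $A=G$ and $j=i$ gives $H^{i+c}(G)=0$. Hence the truncations $G'=\tau_{<i+c}G$ and $G''=\tau_{>i+c}G$ fit into an exact triangle $G'\to G\to G''$. Base change gives an exact triangle
\begin{equation}\label{triangle}
G'\Lt_RS\to C\to G''\Lt_RS
\end{equation}
in the derived category of $S$. Since $S$ has projective dimension $c$ over $R$, the third term has cohomology only in degrees greater than $i$.

We claim that $H^j(G'\Lt_RS)=0$ for all $j\geq i$. For $j=i$, this module lies between $H^{i-1}(G''\Lt_RS)=0$ and $H^i(C)=0$ in the long exact sequence of \eqref{triangle}. Suppose the claim holds for some $j\geq i$. From \eqref{embedding} we get an exact sequence
\[
H^j(G'\Lt_RQ)\to H^{j+1}(G'\Lt_RS)\to H^{j+1}(G'\Lt_RH^c_{\f}(R)).
\]
The first term is zero by \eqref{devissage}, and the last is $H^{j+1+c}(G')=0$ by \eqref{shift}. The claim follows by induction.

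The triangle \eqref{triangle} now identifies $G''\Lt_RS$ with
\[
\tau_{>i}C=\left(0\to W^i(C)\to C^{i+2}\to C^{i+3}\to\cdots\right).
\]
As $R$ has finite global dimension, $G''$ is isomorphic in the derived category to a bounded complex of flat $R$-modules. So $\tau_{>i}C$ has finite flat dimension over $S$. This complex is bounded and its terms other than $W^i(C)$ are flat, so $W^i(C)$ has finite flat dimension as well.
\end{proof}

\subsection{Returning to a finite stage}

\begin{lemma}\label{approx}
Let $S$ be a local ring, and let $W$ be an $S$-module. Suppose either that $W$ is flat, or that $S$ is Gorenstein and $W$ has finite flat dimension. Then every map from a finitely generated module $L$ to $W$ factors through a finitely generated module of finite projective dimension.
\end{lemma}
\begin{proof}
A flat module is a direct limit of finitely generated free modules \cite{Laz}, which settles the first case. In the second case, the theorem of Auslander and Buchweitz \cite{AB} provides an exact sequence of finitely generated modules
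\[
0\to L\to Y\to X\to 0
\]
in which $Y$ has finite projective dimension and $X$ is maximal Cohen--Macaulay or zero. If $\Phi$ is flat, then $\Ext^j_S(X,\Phi)\cong\Ext^j_S(X,S)\otimes_S\Phi=0$ for all $j>0$. By induction on the flat dimension, $\Ext^j_S(X,W)=0$ for all $j>0$. Hence every map $L\to W$ extends to $Y$.
\end{proof}

\begin{proposition}\label{spread}
Let $S$ be a ring of any characteristic, and let $K_0\to K_1\to\cdots$ be a direct system of complexes of finite type with limit $C$. Let $P$ be a prime with $H^i(C)_P=0$. Suppose either that $W^i(C)_P$ is flat, or that $S_P$ is Gorenstein and $W^i(C)_P$ has finite flat dimension. Then there are $e\geq0$ and $h\in S\setminus P$ such that $K_0\to K_e$ is $i$-negligible over $S_h$.
\end{proposition}
\begin{proof}
By Lemma \ref{approx}, the map $W^i(K_0)_P\to W^i(C)_P$ factors through $Y_P$, where $Y$ is a finitely generated $S$-module and $Y_P$ has finite projective dimension. Since $Y_P$ is finitely presented, its map to $W^i(C)_P=\varinjlim W^i(K_a)_P$ lifts to some $W^i(K_a)_P$. Since $W^i(K_0)_P$ is finitely generated, we may increase $a$ so that the composite
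\begin{equation}\label{factor}
W^i(K_0)_P\to Y_P\to W^i(K_a)_P
\end{equation}
is the transition map. The finitely generated module $H^i(K_a)_P$ maps to zero in $H^i(C)_P$, so it maps to zero in $H^i(K_e)_P$ for some $e\geq a$.

All of the modules $Y$, $W^i(K_0)$, $W^i(K_a)$, and $H^i(K_a)$ are finitely generated. So there is an $h\notin P$ such that the factorization \eqref{factor} is defined over $S_h$, and such that $H^i(K_a)_h\to H^i(K_e)_h$ is zero. Some syzygy of $Y$ is free at $P$, so we may also arrange that $Y_h$ has finite projective dimension. The composite $K_0\to K_a\to K_e$ is then $i$-negligible over $S_h$.
\end{proof}

\section{Closed Support in Prime Characteristic}

We can now combine the two preceding sections. No hypothesis is needed on the ring away from the prime under consideration, since Proposition \ref{propagate} holds over every ring of characteristic $p$.

\begin{theorem}\label{general}
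Let $S$ be a ring of prime characteristic $p>0$, let $C$ be the limit of a Frobenius system over $S$, and let $i\in\Z$.
\begin{enumerate}
\item If $S_P$ is a complete intersection and $H^i(C)_P=0$, then $H^i(C)_h=0$ for some $h\notin P$.
\item If $S_P$ is a complete intersection for every nonmaximal prime $P$, then $\Supp H^i(C)$ is closed.
\end{enumerate}
\end{theorem}
\begin{proof}
In the situation of (1), the ring $S_P$ is Gorenstein, and $W^i(C)_P$ has finite flat dimension by Proposition \ref{rigidp}. By Proposition \ref{spread}, some transition map $K_0\to K_e$ is $i$-negligible over some $S_h$ with $h\notin P$. Proposition \ref{propagate}, applied over $S_h$, gives $H^i(C)_h=0$.

For (2), let $Z=\Supp H^i(C)$, and let $P$ be the generic point of an irreducible component of the closure $\overline{Z}$. Every neighborhood of $P$ meets $Z$. If $P$ is not maximal, then $P\in Z$ by (1). If $P$ is maximal, then it is an isolated point of $\overline{Z}$, so again $P\in Z$. Since $Z$ is stable under specialization, $Z=\overline{Z}$.
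\end{proof}

\begin{theorem}\label{main}
Let $S$ be a Noetherian ring of prime characteristic $p>0$ such that $S_P$ is a complete intersection for every nonmaximal prime $P$. Then $H^i_I(S)$ has Zariski closed support for every ideal $I$ and every $i\geq0$. In particular, this holds when $S$ is the quotient of a regular ring of characteristic $p$ by a regular sequence of any length.
\end{theorem}
\begin{proof}
Apply Theorem \ref{general} to the Frobenius system of Example \ref{cech}.
\end{proof}

For this system, Theorem \ref{rigid} may be used in place of Proposition \ref{rigidp}.

\subsection{Koszul Cohomology of $F$-modules}

Gintz and Zhang prove the next statement for the lowest and highest Koszul cohomology modules, and for sequences of length two. They ask whether it holds for all regular sequences \cite[Question 4.2]{GZ}.

\begin{corollary}
Let $R$ be a regular ring of prime characteristic $p>0$, let $M$ be an $F$-finite $F$-module, and let $\f=f_1,\ldots,f_c$ be any sequence in $R$. Then every Koszul cohomology module $H^j(\f;M)$ has closed support.
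\end{corollary}
\begin{proof}
We work with the Koszul homology $H_l(\f;M)\cong H^{c-l}(\f;M)$. If $\f$ is a regular sequence, this module is $\Tor_l^R(M,R/\f)$, and the statement follows from Example \ref{fmod} and Theorem \ref{general}.

In general, let $R'=R[u_1,\ldots,u_c,v_1,\ldots,v_c]$, and let $\f'$ be the regular sequence with terms $f_j-u_jv_j$. Put $M'=M\otimes_RH^c_{(u_1,\ldots,u_c)}(R')$. If $M$ is generated by $\beta:L\to\F(L)$, then $M'$ is the $F$-finite $F$-module over $R'$ generated by the map $\beta\otimes(u_1\cdots u_c)^{p-1}$ on $L\otimes_RR'/(u_1,\ldots,u_c)$. Hence $H:=H_l(\f';M')$ has closed support in $\Spec R'$. Choose a finitely generated $R'$-submodule $H_0\subseteq H$ with the same support. For $P\in\Spec R$, we have $H_P=0$ if and only if $(H_0)_P=0$. So the support of $H$ over $R$ is the closed set $V(R\cap\Ann_{R'}H_0)$.

Let $t_j=u_jv_j$. As a module over $R[t]=R[t_1,\ldots,t_c]$,
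\[
M'\cong\bigoplus_{a_1,\ldots,a_c\geq1}M[t]/(t_1^{a_1},\ldots,t_c^{a_c})M[t],
\]
where the summand shown is generated by $M\otimes u_1^{-a_1}\cdots u_c^{-a_c}$. The elements $t_j^{a_j}$ form a regular sequence on $M[t]$, and so do the elements $f_j-t_j$. Computing the Koszul homology of $M[t]$ on all $2c$ of these elements in two ways, we obtain an isomorphism of $R$-modules
\[
H\cong\bigoplus_{a_1,\ldots,a_c\geq1}H_l(f_1^{a_1},\ldots,f_c^{a_c};M).
\]
For any $x,y\in R$, the Koszul complexes on $x$, $xy$, and $y$ form an exact triangle. By induction on $\sum a_j$, every summand therefore vanishes at each prime where $H_l(\f;M)$ vanishes. So $H$ and $H_l(\f;M)$ have the same support over $R$.
\end{proof}

\subsection{Cohomological Dimension}

When all of the higher cohomology vanishes too, the cokernel is flat, and the complete intersection hypothesis can be dropped. For the highest nonzero local cohomology module, closed support was known when its degree is at most two \cite{HKM}, and in characteristic $p$ when its degree is the number of generators of the ideal \cite{Kat05}.

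\begin{theorem}
Let $S$ be any Noetherian ring of prime characteristic $p>0$, let $I$ be an ideal, and let $M$ be a finitely generated $S$-module. For every $i$, the set $\bigcup_{j\geq i}\Supp H^j_I(M)$ is closed. In particular, the highest nonzero local cohomology module of $M$ with respect to $I$ has closed support.
\end{theorem}
\begin{proof}
The cohomological dimension of a finitely generated module with respect to an ideal depends only on the support of the module \cite[Theorem 2.2]{DNT}. Applying this at each prime, we may replace both $M$ and $S$ by $S/\Ann M$.

Let $C$ be a \v{C}ech complex for $I$, and let $P$ be a prime such that $H^j(C)_P=0$ for all $j\geq i$. For each such $j$, there is an exact sequence
\[
0\to W^j(C)_P\to C^{j+2}_P\to W^{j+1}(C)_P\to0.
\]
Since $W^j(C)=0$ for large $j$, descending induction shows that $W^j(C)_P$ is flat for all $j\geq i$. By Propositions \ref{spread} and \ref{propagate}, each $H^j(C)$ with $j\geq i$ vanishes in a neighborhood of $P$. Only finitely many of these modules are nonzero, so a single neighborhood works for all of them.
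\end{proof}

\subsection{Reduction from Characteristic Zero}

Although a negligible map does not imply vanishing in characteristic zero, it can be reduced modulo primes.

\begin{theorem}\label{modp}
Let $S$ be a finitely generated $\Z$-algebra such that the local rings of $S_{\Q}=S\otimes\Q$ are complete intersections, and let $I$ be an ideal of $S$. If $H^i_I(S_{\Q})=0$, then $H^i_I(S/pS)=0$ for all but finitely many primes $p$.
\end{theorem}
\begin{proof}
Let $\g$ generate $I$, and let $P$ be a prime of $S$ with $P\cap\Z=0$. By Theorem \ref{rigid} and Proposition \ref{spread}, there are $h\notin P$ and $t\geq1$ such that $K(\g)\to K(\g^{[t]})$ is $i$-negligible over $S_h$. Write this map as $\psi\alpha$, with middle complex $K'$, and let $Y$ be a finitely generated $S_h$-module of finite projective dimension through which $W^i(\alpha)$ factors.

The modules $S_h$, $Y$, and $H^{i+1}(K')$ have finitely many associated primes, so all but finitely many $p$ are nonzerodivisors on all three. For such a $p$, the module $Y/pY$ has finite projective dimension over $S_h/pS_h$, and $H^i(K')\to H^i(K'/pK')$ is surjective. It follows that $K(\g)\to K(\g^{[t]})$ is $i$-negligible over $S_h/pS_h$. The same is then true of $K(\g)\to K(\g^{[p^e]})$ for $p^e\geq t$, so $H^i_I(S/pS)_h=0$ by Proposition \ref{propagate}.

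Finitely many of the elements $h$ obtained in this way generate the unit ideal of $S_{\Q}$. They generate the unit ideal of $S/pS$ for all but finitely many $p$, and the theorem follows.
\end{proof}

The converse of Theorem \ref{modp} is false, by Example \ref{roberts}.

\section{A Gorenstein Ring with Nonclosed Support}

Lemma \ref{approx} needs only the Gorenstein property, so one might hope that Theorem \ref{main} extends to Gorenstein rings. In this section we show that it does not. The mechanism is that of Bhatt and Ma \cite{BM}: a line bundle of degree zero can have infinite order generically and finite order at infinitely many closed points. We apply it to the classical blowup of the plane at nine points of a cubic, and then pass to a divisor in a product in order to make the cone Gorenstein.

Let $k$ be any field, and let $E\subseteq\PP^2_k$ be an elliptic curve in Weierstrass form with origin $o$. Let $B=\Spec A$ be a nonempty affine open subset of $E\setminus\{o\}$, and let $\KK$ be the fraction field of $A$. We will shrink $B$ by inverting nonzero elements of $A$, which removes only finitely many closed points. The generic point of $B$ is not a torsion point of $E$, while infinitely many closed points of $B$ are.

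Blow up $\PP^2_B$ nine times in succession, each time along a section of the strict transform of $E\times B$, which remains isomorphic to $E\times B$. We use the section $o\times B$ the first eight times and the diagonal section the last time. The result is a smooth projective family of surfaces $\mathcal{X}\to B$ with a divisor $\mathcal{D}\cong E\times B$. For each point $b\in B$, the fibers $D_b\subseteq X_b$ satisfy
\[
H^1(X_b,\OO)=H^2(X_b,\OO)=0,\qquad\omega_{X_b}\cong\OO(-D_b),\qquad N_b:=\OO(D_b)|_{D_b}\cong\OO_{D_b}(o-b).
\]
Put $\mathcal{U}=\mathcal{X}\setminus\mathcal{D}$. We write $X$, $D$, $U$, and $N$ for the objects over the generic point.

Fix an ample line bundle $\mathcal{L}$ on $\mathcal{X}$, with restriction $L$ to $X$. After replacing $\mathcal{L}$ by a power, we may assume that $L$ and $L(D)$ are very ample. By Serre vanishing and duality, we may also assume that
\begin{equation}\label{serre}
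H^j(X,L^a)=0\quad\text{if $a\geq0$ and $j>0$, or if $a<0$ and $j<2$.}
\end{equation}

\begin{lemma}\label{surface}
We have $H^j(U,L^a)=0$ for all $j>0$ and $a\geq0$. On the other hand, $H^1(\mathcal{U},\OO)\otimes_AA_b\neq0$ for every closed point $b\in B$ that is a torsion point of $E$.
\end{lemma}
\begin{proof}
For $a\geq0$ and $n\geq1$, consider the exact sequence
\[
0\to L^a((n-1)D)\to L^a(nD)\to L^a|_D\otimes N^n\to0.
\]
The last term is a line bundle on a curve of genus one. It has positive degree if $a>0$, and it is nontrivial of degree zero if $a=0$. In either case it has no higher cohomology, and in the second case it has no nonzero sections. Using \eqref{serre}, induction on $n$, and a direct limit, we get the stated vanishing and also $H^0(U,\OO)=\KK$.

Now let $N_b$ have finite order $n$. The same induction on $X_b$ gives $H^1(X_b,\OO((n-1)D_b))=0$. So a nonzero section of $N_b^n\cong\OO_{D_b}$ lifts to $\OO(nD_b)$, and gives a nonconstant regular function on $U_b$. The ring $H^0(\mathcal{U},\OO)\otimes_AA_b$ lies between the discrete valuation ring $A_b$ and $\KK$, and it is not $\KK$ because $U_b$ is nonempty. It therefore equals $A_b$. Multiplication by a uniformizer now gives an exact sequence
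\[
A_b\to H^0(U_b,\OO)\to H^1(\mathcal{U},\OO)\otimes_AA_b
\]
in which the first map is not surjective.
\end{proof}

On $\mathcal{X}\times_k\PP^3_k$, let $\OO(a)$ denote $\mathcal{L}^a\boxtimes\OO_{\PP^3}(a)$. Since $\KK$ is infinite, Bertini's theorem gives a smooth divisor $Z$ on $Y=X\times_k\PP^3_k$ in the very ample linear system of $L(D)\boxtimes\OO_{\PP^3}(5)$. After shrinking $B$, it is the generic fiber of a divisor $\mathcal{Z}$ in the linear system of $\mathcal{L}(\mathcal{D})\boxtimes\OO_{\PP^3}(5)$ that is smooth over $B$. Define
\[
S=\bigoplus_{a\geq0}H^0(\mathcal{Z},\OO(a)).
\]
This is a finitely generated, torsion-free $A$-algebra.

\begin{lemma}\label{gorenstein}
After shrinking $B$, the ring $S$ is a normal Gorenstein domain of dimension six, and it is regular outside a closed subset of dimension one.
\end{lemma}
\begin{proof}
By \eqref{serre} and the K\"unneth formula, $H^j(Y,\OO(a))=0$ for $1\leq j\leq4$ and all $a\in\Z$. As $Y$ has dimension five, Serre duality gives the same vanishing for $\omega_Y(a)$. Now $\OO(-Z)\cong\omega_Y(-1)$, so there are exact sequences
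\[
0\to\omega_Y(a-1)\to\OO_Y(a)\to\OO_Z(a)\to0.
\]
It follows that $H^0(Z,\OO)=\KK$, and that $H^j(Z,\OO(a))=0$ for $1\leq j\leq3$ and all $a$. Adjunction gives $\omega_Z\cong\OO_Z(1)$. Thus $S\otimes_A\KK$ is the section ring of a smooth connected fourfold, and is a normal domain of dimension five. The vanishing of the intermediate cohomology makes it Cohen--Macaulay, and its canonical module $\bigoplus_aH^0(Z,\omega_Z(a))$ is free of rank one. So it is Gorenstein; see \cite[Chapter 5]{GW}.

Hence $S$ is a domain of dimension six. The locus where it fails to be normal or fails to be Gorenstein is closed and misses the generic fiber. By Chevalley's theorem, this locus has finite image in $B$, and we remove that image. Finally, $S_0=A$, and $\Spec S\setminus V(S_+)$ is a $\mathbb{G}_m$-torsor over the regular scheme $\mathcal{Z}$.
\end{proof}

\begin{theorem}
Over every field $k$, there is a finitely generated normal Gorenstein domain $S$ of dimension six, regular outside a closed subset of dimension one, and an ideal $I\subseteq S$ such that $\Supp H^2_I(S)$ is not closed.
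\end{theorem}
\begin{proof}
Take $S$ as in Lemma \ref{gorenstein}, and let $\mathcal{V}=\mathcal{Z}\cap(\mathcal{U}\times\PP^3)$. Let $I$ be generated by the homogeneous elements of positive degree that vanish on $\mathcal{Z}\setminus\mathcal{V}$. Then $\Spec S\setminus V(I)$ is the $\mathbb{G}_m$-torsor over $\mathcal{V}$ associated with $\OO(1)$, so
\[
H^2_I(S)\cong\bigoplus_{a\in\Z}H^1(\mathcal{V},\OO(a)).
\]
Since $\OO(\mathcal{D})$ is trivial on $\mathcal{U}$, we have exact sequences on $\mathcal{U}\times\PP^3$
\[
0\to\mathcal{L}^{a-1}\boxtimes\OO_{\PP^3}(a-5)\to\mathcal{L}^a\boxtimes\OO_{\PP^3}(a)\to\OO_{\mathcal{V}}(a)\to0.
\]
For a line bundle $\mathcal{M}$ on $\mathcal{U}$ and $j\leq2$, the K\"unneth formula reads
\[
H^j(\mathcal{U}\times\PP^3,\mathcal{M}\boxtimes\OO_{\PP^3}(m))\cong H^j(\mathcal{U},\mathcal{M})\otimes_kH^0(\PP^3,\OO(m)),
\]
which is zero if $m<0$. Over the generic point, Lemma \ref{surface} therefore shows that the first two terms of the exact sequence have neither $H^1$ nor $H^2$, for every $a\in\Z$. So $H^2_I(S)\otimes_A\KK=0$. Taking $a=0$ over $A$, we find instead that $H^1(\mathcal{V},\OO)\cong H^1(\mathcal{U},\OO)$. By Lemma \ref{surface} again, $H^2_I(S)\otimes_AA_b\neq0$ for infinitely many closed points $b$.

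The image of $\Supp H^2_I(S)$ in the curve $B$ is thus infinite and omits the generic point, so it is not constructible. By Chevalley's theorem, $\Supp H^2_I(S)$ is not closed.
\end{proof}

\end{document}
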